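\documentclass[11pt]{amsart}

\usepackage{amsthm}
\usepackage{amssymb}
\usepackage[british]{babel}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmw}{Theorem}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}{Definition}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\diam}{\operatorname{diam}}

\title[Equivariant resolution of wild group actions]{Equivariant resolution of wild group actions on three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{57M60, 57M30, 57N60, 57S17}

\begin{document}

\begin{abstract}
We show that every continuous action of a finite group on a closed three-manifold is obtained from an essentially unique smooth action by collapsing the elements of an invariant shrinkable decomposition. In particular, all finite groups of homeomorphisms of the three-sphere arise in this way from orthogonal groups.
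\end{abstract}
\maketitle

\section{Introduction}

An action of a finite group on a $3$-manifold is called \emph{wild} if it is not smooth with respect to any smooth structure. Locally linear actions are never wild \cite{KL}. Neither are piecewise linear actions, by a theorem of Lange that also holds in dimension four \cite{Lange}. On the other hand, Bing found a wild involution of $S^3$ \cite{Bing52}, and there are in fact uncountably many inequivalent wild actions \cite{Bing64}. Bing's involution is the quotient of an orthogonal reflection by an invariant decomposition of $S^3$ into points and arcs that can be shrunk, but not equivariantly.

Let a finite group $G$ act continuously on a closed manifold $M$. We call an equivariant map $\pi\colon N\to M$ from a smooth $G$-manifold a \emph{resolution} of the action if it is a uniform limit of homeomorphisms, which need not be equivariant. This says precisely that the fibres of $\pi$ form a shrinkable decomposition \cite{Daverman}. In dimension three it is equivalent to the fibres being cellular \cite{Armentrout}. We show that Bing's construction accounts for all wild actions, and that a wild action remembers the smooth action it came from.

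\begin{thmw}
Let $\varphi$ be a continuous action of a finite group $G$ on a closed $3$-manifold $M$, and let $\varepsilon>0$.
\begin{enumerate}
\item[(i)] The action has a resolution. More precisely, there are a smooth action $\psi$ on $M$ and a homotopy $p_t\colon M\to M$, $t\in[0,1]$, within distance $\varepsilon$ of $p_0=\id$, such that $p_t$ is a homeomorphism for $t<1$ and
\[
p_1\circ\psi(g)=\varphi(g)\circ p_1\quad\text{for all } g\in G.
\]
\item[(ii)] For any two resolutions $\pi\colon N\to M$ and $\pi'\colon N'\to M$ there is an equivariant homeomorphism $h\colon N\to N'$ with $d(\pi'\circ h,\pi)<\varepsilon$.
\end{enumerate}
\end{thmw}

No orientability is assumed. Both statements fail in dimension four (cf.\ Section~\ref{sub:higher}).

The closest earlier result is Pardon's theorem that every continuous action of a finite group on a $3$-manifold is a uniform limit of smooth actions \cite{Pardon}, and we use it. It does not relate different approximations to each other, and it does not provide an equivariant map from any of them to the limit. The missing step is the following stability theorem, whose proof takes up most of this paper.

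\begin{thm}\label{thm:stability}
Let $\varphi$ be a continuous action of a finite group on a closed smooth $3$-manifold. For every $\varepsilon>0$ there is a $\delta>0$ such that any two smooth actions within distance $\delta$ of $\varphi$ are conjugate by a homeomorphism within distance $\varepsilon$ of the identity.
\end{thm}

For smooth $\varphi$ this is a $C^0$ counterpart of Palais' theorem that $C^1$-close actions are conjugate \cite{Palais}. We record three consequences.

\begin{cor}\label{cor:sphere}
Every continuous action of a finite group on $S^3$ is resolved by an orthogonal action, which is unique up to equivariant homeomorphism. The given action extends to an action on the closed $4$-ball that is conjugate to a linear action on the interior.
\end{cor}

\begin{cor}\label{cor:space}
The space of continuous actions of $G$ on a closed smooth $3$-manifold is locally path connected. Its components correspond bijectively to the smooth actions up to conjugation by homeomorphisms isotopic to the identity.
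\end{cor}

\begin{cor}\label{cor:orbit}
A resolution $\pi\colon N\to M$ of an action on a closed $3$-manifold induces cell-like maps $N^H\to M^H$ and $N/H\to M/H$ for all subgroups $H<G$. If $M$ is oriented and $G$ preserves the orientation, then $(M/G)\times\R^2$ is homeomorphic to the manifold $(N/G)\times\R^2$.
\end{cor}

Special cases of Corollary~\ref{cor:space} were known. Edmonds treated free actions \cite{Edmonds76}, and Craggs treated involutions of $S^3$ that fix a $2$-sphere \cite{CraggsInv}. Their methods let us conjugate two approximations so that they agree outside a neighbourhood of a wildly embedded graph. The main point is to enclose this neighbourhood in an invariant handlebody with small handles, with bounds that do not depend on the approximation. We do this by a controlled and equivariant version of a compression argument of McMillan \cite{McMillan}. Inside the handlebody the conjugation is obtained by coning. As in \cite{Lange}, this last step rests on the linearisation theorem of Dinkelbach and Leeb \cite{DL}.

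\section{Preliminaries}

Throughout, $M$ is a closed connected smooth $3$-manifold with a Riemannian distance $d$, and $\varphi$ is a continuous action of a finite group $G$ on $M$. Maps and actions are compared in the supremum metric. By Newman's theorem \cite[III.9]{Bredon} all actions close to $\varphi$ have the same kernel as $\varphi$, so we assume that they are faithful. Corners of submanifolds are rounded without mention.

\subsection{Homeomorphisms close to the identity}

A homeomorphism between smooth $3$-manifolds can be approximated by diffeomorphisms, relative to any closed set near which it is already a diffeomorphism \cite{Moise,Munkres}. The homeomorphism group of $M$ is locally contractible \cite{EK}. The deformation theorem of Edwards and Kirby \cite[Thm.~5.1]{EK}, combined with the approximation just mentioned, gives the following extension statement.

\begin{lem}\label{lem:EK}
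Let $C,D\subset M$ be compact and let $U$ be an open neighbourhood of $C$. Let $e_n\colon U\to M$ be smooth embeddings that converge to the inclusion and equal the identity on the intersection of $U$ with a neighbourhood of $D$. Then for large $n$ there are diffeomorphisms $k_n\to\id$ of $M$ that equal $e_n$ on a neighbourhood of $C$ and equal the identity on a neighbourhood of $D\cup(M\setminus U)$. All these neighbourhoods are independent of $n$.
\end{lem}

We also need the uniqueness of tame approximations of a wild surface. It is due to Craggs \cite{CraggsIso} and is used in the smooth category in \cite{Pardon}.

\begin{thm}\label{thm:craggs}
Let $\iota\colon\Sigma\to M$ be a topological embedding of a closed surface, and let $\iota_n$ and $\iota_n'$ be smooth embeddings converging to $\iota$. Then for large $n$ there are diffeomorphisms $c_n\to\id$ of $M$ with $c_n(\iota_n'(\Sigma))=\iota_n(\Sigma)$.
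\end{thm}

\subsection{Equivariant discs and coning}

A subset of a $G$-manifold is called \emph{equivariant} if each of its translates is equal to it or disjoint from it. We use the equivariant loop theorem and Dehn lemma of Meeks and Yau \cite{MY} (cf.\ \cite{Edmonds86,JR} for actions that need not preserve the orientation).

\begin{thm}\label{thm:MY}
Let $G$ act smoothly on an orientable $3$-manifold $X$.
\begin{enumerate}
\item[(i)] Let $F\subset\partial X$ be an invariant compact surface. If some component of $F$ is not $\pi_1$-injective in $X$, then an essential curve in $F$ bounds an equivariant properly embedded disc in $X$.
\item[(ii)] Let $c\subset\partial X$ be an equivariant simple closed curve whose two sides in $\partial X$ are not interchanged by any element of $G$. If $c$ is null-homotopic in $X$, then it bounds an equivariant properly embedded disc.
\end{enumerate}
\end{thm}

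Every smooth action of a finite group on $S^3$, or on a closed ball of dimension at most three, is conjugate to an orthogonal action \cite{DL}. Extending radially, we obtain

\begin{lem}\label{lem:cone}
Let a finite group act smoothly on two closed balls of the same dimension $n\leq3$. Then every equivariant homeomorphism between their boundaries extends to an equivariant homeomorphism between the balls.
\end{lem}

\subsection{Compressing invariant surfaces}\label{sub:compress}

In this section $\psi$ is a smooth action on $M$, and invariance refers to $\psi$. A \emph{domain} is a compact smooth $3$-dimensional submanifold of $M$, not necessarily connected.

Suppose that $C$ is compact, $O$ is open and $\psi(G)C\subset O$. Then $O$ contains an invariant open neighbourhood of $C$. It also contains an invariant domain with $C$ in its interior and with boundary transverse to a given surface, namely a generic sublevel set of an invariant function. The hypothesis holds for all $\psi$ close to $\varphi$ whenever $\varphi(G)C\subset O$. We use these remarks freely.

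\begin{dfn}
A \emph{domain with arcs} $(Y,\Gamma)$ consists of an invariant domain $Y$ and an invariant finite union $\Gamma$ of disjoint arcs properly embedded in $M\setminus\inte Y$. It is \emph{absorbed within} $R\subset M$ by $(Y',\Gamma')$ if, for every neighbourhood of $Y'\cup\Gamma'$, some equivariant diffeomorphism of $M$ supported in $R$ maps $Y\cup\Gamma$ into this neighbourhood.
\end{dfn}

Absorption is transitive, since the preimage of a neighbourhood under one of these diffeomorphisms is again a neighbourhood.

\begin{lem}\label{lem:compress}
Let $(Y,\Gamma)$ be a domain with arcs and let $R$ be an invariant orientable domain with $\partial R$ transverse to $\partial Y$. Then $(Y,\Gamma)$ is absorbed within $R$ by a domain with arcs $(Y',\Gamma')$ that coincides with it outside $R$ and has the following properties. The surface $\partial Y'$ is obtained from $\partial Y$ by compressions in $\inte R$, and every component of $\partial Y'\cap R$ is $\pi_1$-injective in $R$.

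In particular, if a component of $\partial Y$ lies in $\inte R$ and all its loops are null-homotopic in $R$, then it is replaced by spheres.
\end{lem}

\begin{proof}
Suppose that some component of $\partial Y\cap R$ is not $\pi_1$-injective in $R$. By van Kampen's theorem, some component is not $\pi_1$-injective in $R\cap Y$ or in $R\setminus\inte Y$. Theorem~\ref{thm:MY}(i) provides an equivariant compressing disc $D\subset\inte R$.

This disc has an equivariant neighbourhood $D^+\times[-1,1]\subset\inte R$, where $D^+$ is a slightly larger disc, that meets $\partial Y$ in $\partial D\times[-1,1]$. Its stabiliser acts orthogonally on both factors. Choose a short closed interval $J\subset(0,1)$ such that $\Gamma$ has no endpoint in $\partial D\times J$ and is transverse to $D\times\partial J$.

If $D$ lies outside $Y$, we add the orbit of $D\times J$ to $Y$ and remove its interior from $\Gamma$. This only enlarges $Y\cup\Gamma$.

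If $D$ lies in $Y$, we remove the orbit of $D\times\inte J$ from $Y$ and add the orbit of $\{0\}\times J$ to $\Gamma$. After shrinking $D^+$, the old arcs miss $D^+\times J$. An equivariant radial squeeze supported in the orbit of $D^+\times J$ pushes $D\times J$ into any given neighbourhood of $(D\times\partial J)\cup(\{0\}\times J)$.

In both cases the new pair absorbs the old one. Consider the sum of $(2-\chi(F))^2$ over the components $F$ of $\partial Y\cap R$. It decreases under a compression along an essential curve and is unchanged by a compression along an inessential one. Hence the process terminates.

After each compression, any loop in the new surface can be pushed off the added discs into the previous surface. So the property of being closed and having all loops null-homotopic in $R$ is inherited. This proves the last assertion.
\end{proof}

Fix $\rho>0$ such that closed metric balls of radius at most $\rho$ are smooth balls whose translates under all actions within distance $\rho$ of $\varphi$ have diameter less than $\diam(M)/3$. We call such metric balls \emph{small}, and we assume from now on that $d(\psi,\varphi)<\rho$.

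\begin{lem}\label{lem:fill}
Let $Y$ be an invariant domain each of whose boundary components is a sphere contained in a small ball. Suppose that $Y$ and these small balls do not cover $M$. Then $Y$ lies in an invariant union of disjoint balls, each bounded by a component of $\partial Y$ and contained in the corresponding small ball.
\end{lem}

\begin{proof}
By Alexander's theorem each of the spheres bounds a ball inside its small ball. This is its only side of diameter less than $\diam(M)/3$, so these balls are permuted by $G$. Any two of them are disjoint or nested. The complement of the maximal ones is connected and disjoint from $\partial Y$. It is not contained in $Y$, and hence it is disjoint from $Y$.
\end{proof}

\begin{lem}\label{lem:ball}
Let $x\in M$ have stabiliser $G_x$ under $\varphi$, and let $O$ be a neighbourhood of $x$. There is a neighbourhood $O_0$ of $x$ such that every smooth action $\psi$ sufficiently close to $\varphi$ has a $\psi(G_x)$-invariant ball $B$ with $O_0\subset B\subset O$.
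\end{lem}

\begin{proof}
We may assume that $G=G_x$. Choose small balls $B_2\subset B_1\subset B_0\subset O$ centred at $x$ with $\varphi(G)B_{i+1}\subset\inte B_i$, and set $A=B_1\setminus\inte B_2$. Let $O_0\subset B_2$ be a closed ball about $x$ that is disjoint from $\varphi(G)A$.

For $\psi$ close to $\varphi$ there are invariant domains $Y$ and $R$ with
\[
B_2\subset\inte Y,\qquad Y\subset\inte B_1,\qquad A\subset R\subset \inte B_0\setminus O_0 .
\]
The surface $\partial Y$ lies in the simply connected shell $\inte A\subset R$. Lemma~\ref{lem:compress} replaces $Y$ by an invariant domain between $O_0$ and $B_0$ that is bounded by spheres. Apply Lemma~\ref{lem:fill} and let $B$ be the ball containing $O_0$. It is invariant, because $\psi(G)x\subset O_0$ for $\psi$ close to $\varphi$.
\end{proof}

\subsection{The singular set}\label{sub:singular}

By Smith theory, the components of the fixed set of a homeomorphism of $M$ of prime order are closed topological manifolds of dimension at most two. The dimension is one exactly where the local orientation is preserved (cf.\ \cite{Borel,Pardon}). A two-dimensional component can only occur for an involution and is called a \emph{mirror}. Recall also that finite group actions on manifolds of dimension at most two are conjugate to smooth actions.

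\begin{lem}\label{lem:singular}
There is a $\varphi$-invariant subset $S\subset M$, homeomorphic to a finite complex of dimension at most one, such that the points of $M\setminus S$ with nontrivial stabiliser form finitely many disjoint open $2$-cells. Each of these cells is equivariant and lies in a mirror of an involution $r$, and its stabiliser is $\{1,r\}$.
\end{lem}

\begin{proof}
We claim that for $H\neq1$ the fixed set $M^H$ is a finite disjoint union of closed manifolds of dimension at most two. For solvable $H$ this follows from the above by induction along a composition series.

Suppose that $H$ is not solvable and fixes $x$. By Pardon's theorem and Lemma~\ref{lem:ball}, the group $H$ acts smoothly and faithfully on a ball. It is thus isomorphic to a subgroup of $O(3)$ and contains $A_5$. Hence it contains a subgroup $\Z_2\times\Z_2$ that preserves the local orientation at $x$. By the Borel formula \cite[Ch.~XIII]{Borel}, the dimension $k$ at $x$ of the fixed set of this subgroup satisfies $3-k=3(1-k)$. So $x$ is isolated in $M^H$, and the claim follows.

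Let $S_0$ be the union of the components of dimension at most one of all the sets $M^H$. The intersection of a component of $M^H$ with a component of $M^{H'}$ is a union of components of $M^{\langle H,H'\rangle}$. Therefore $S_0$ is a finite complex that meets each mirror in a subcomplex.

If $x\notin S_0$ and $G_x\neq1$, then $G_x$ fixes a surface through $x$. No element of prime order in $G_x$ can then preserve the local orientation, so $G_x$ has order two. In particular, distinct mirrors meet only in $S_0$. Triangulate the mirrors $G$-equivariantly and compatibly with $S_0$, so that the stabiliser of each triangle fixes it pointwise. We obtain $S$ by adding the $1$-skeleta to $S_0$.
\end{proof}

\section{Proof of the main result}

We fix $S$ as in Lemma~\ref{lem:singular}. Both $S$ and the mirrors may be wildly embedded in $M$. To prove Theorem~\ref{thm:stability} we consider two sequences of smooth actions $\psi_n\to\varphi$ and $\psi_n'\to\varphi$. We first make them agree away from $S$, and then deal with a neighbourhood of $S$.

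\subsection{Mirrors of nearby involutions}

\begin{lem}\label{lem:mirror}
Let $\Sigma$ be a mirror of an involution $r$ of $M$, and let $r_n\to r$ be smooth involutions. Then for large $n$ there are smooth embeddings $\Sigma\to M$, converging to the inclusion, whose images $\Sigma_n$ are mirrors of $r_n$.
\end{lem}

\begin{proof}
Let $W$ be a compact neighbourhood of $\Sigma$ that contains no other fixed points of $r$, and let $\Sigma_n$ be the set of fixed points of $r_n$ in $W$. For large $n$ it lies in any given neighbourhood of $\Sigma$, so its components are closed smooth manifolds. We use reduced homology with coefficients in $\Z_2$, including degree $-1$, and make the following claim.

\smallskip
$(*)$ For every $\alpha>0$ there is a $\beta>0$ such that, for large $n$ and all $x\in\Sigma$, the inclusion $\Sigma_n\cap B_\beta(x)\to\Sigma_n\cap B_\alpha(x)$ is zero on homology.
\smallskip

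This is the usual local Smith argument. We may assume that $B_\alpha(x)\subset W$. Since $r$ is uniformly continuous and fixes $x$, we can choose $\beta$ such that for large $n$ there are $r_n$-invariant open sets
\[
B_\beta(x)\subset U_0\subset U_1\subset\dots\subset U_5\subset B_\alpha(x)
\]
with a metric ball between any two consecutive ones. For $U=U_j$ write $F=U\cap\Sigma_n$ and $E_i=H_i(U/r_n,F)$. The Smith sequence \cite[III.3]{Bredon}
\[
E_{i+1}\xrightarrow{\ \partial\ }E_i\oplus\tilde H_i(F)\longrightarrow\tilde H_i(U)
\]
is exact and natural. Let $a\in\tilde H_i(U_0\cap\Sigma_n)$. In $U_1$ we have $(0,a)=\partial b_1$, in $U_2$ we have $(b_1,0)=\partial b_2$, and so on. The class $b_5$ has degree at least four and vanishes. Going backwards, $b_4,\dots,b_1$ and $a$ all vanish in $U_5$. This proves $(*)$.

In degree $-1$ the claim shows that $\Sigma_n\to\Sigma$ in the Hausdorff metric. In degree $0$ it shows that the $\Sigma_n$ are uniformly locally connected, and thus connected for large $n$. Like $r$, the involution $r_n$ reverses the local orientation near $\Sigma$. Hence $\Sigma_n$ is a closed surface.

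Let $\alpha$ be small and let $P\subset\Sigma_n\cap B_\beta(x)$ be a compact connected subsurface. By $(*)$, each boundary circle of $P$ bounds a compact subsurface of $\Sigma_n\cap B_\alpha(x)$. One of these subsurfaces contains $P$, since otherwise their union with $P$ would be all of $\Sigma_n$. Applying $(*)$ at a larger scale, we see that its $1$-cycles bound in $\Sigma_n$. So its intersection form vanishes and it is a disc.

It follows that the surfaces $\Sigma_n$ are uniformly locally contractible. Hence there are homotopy equivalences between $\Sigma_n$ and $\Sigma$ for which the maps and the homotopies move points by distances tending to zero \cite{Petersen}. A homotopy equivalence from a surface to $\Sigma$ with sufficiently small homotopies, measured in $\Sigma$, is arbitrarily close to a homeomorphism \cite{Jakobsche}, and hence to a diffeomorphism. The inverses of these diffeomorphisms are the required embeddings.
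\end{proof}

\subsection{Conjugating away from the graph}

We say that a property holds \emph{near} a compact set if it holds for large $n$ on a neighbourhood of this set that is independent of $n$. To \emph{adjust} the sequence $\psi_n'$ means to conjugate it by diffeomorphisms that converge to the identity. The adjusted sequence still converges to $\varphi$.

\begin{prp}\label{prp:away}
Let $L\subset M\setminus S$ be compact. After an adjustment we have $\psi_n(g)=\psi_n'(g)$ near $L$ for all $g\in G$.
\end{prp}

\begin{proof}
Suppose that the two sequences already agree near a $\varphi$-invariant compact set $D$. We describe two adjustments that preserve this property.

\emph{Step 1: spreading over an orbit.} Let $C$ be a compact set that is equivariant for $\varphi$, with stabiliser $H$, and suppose that $\psi_n(h)=\psi_n'(h)$ near $C$ for all $h\in H$. Let $g_1,\dots,g_m$ represent $G/H$. On disjoint neighbourhoods of the sets $\varphi(g_i)C$ put
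\[
e_n=\psi_n(g_i)\,\psi_n'(g_i)^{-1}.
\]
These embeddings converge to the inclusion and are the identity near $D$. Let $k_n$ be given by Lemma~\ref{lem:EK}. For $x$ near $C$ and $g=g_ih$ we have
\[
k_n(\psi_n'(g)x)=\psi_n(g_i)\psi_n'(h)x=\psi_n(g)x .
\]
Thus $k_n\psi_n'k_n^{-1}$ agrees with $\psi_n$ near $D\cup\varphi(G)C$.

\emph{Step 2: folding along a mirror.} Let $C$ be a closed disc, disjoint from $D$, in one of the $2$-cells of Lemma~\ref{lem:singular}. Let $r\in G$ be the involution fixing it and set $r_n=\psi_n(r)$. By Lemma~\ref{lem:mirror} and Theorem~\ref{thm:craggs} there are diffeomorphisms $c_n\to\id$ such that $r_n$ and $r_n'=c_n\psi_n'(r)c_n^{-1}$ have a common mirror $\Sigma_n$ approximating the mirror through $C$. By the uniqueness of tubular neighbourhoods, an arbitrarily small further change of $c_n$ achieves $r_n=r_n'$ on some neighbourhood of $\Sigma_n$, which may depend on $n$.

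The disc $C$ has a neighbourhood $U$ that is contractible in $M$. So there is a locally constant function $s_n\colon U\setminus\Sigma_n\to\{\pm1\}$ that changes sign across $\Sigma_n$. On a smaller connected neighbourhood of $C$, the functions $s_n\cdot(s_n\circ r_n)$ and $s_n\cdot(s_n\circ r_n')$ are locally constant and equal $-1$ next to $\Sigma_n$. Hence both involutions reverse the sign $s_n$ near $C$. Near $C$ define
\[
e_n(x)=\begin{cases} r_nr_n'(x)&\text{if } s_n(x)=-1,\\ x&\text{otherwise.}\end{cases}
\]
These are smooth embeddings that converge to the inclusion and satisfy $e_nr_n'=r_ne_n$. Applying Lemma~\ref{lem:EK} to $e_nc_n$, we obtain an adjustment after which $\psi_n(r)=\psi_n'(r)$ near $C$.

Now choose one closed disc for each orbit of $2$-cells, so large that the orbits of these discs cover the points of $L$ with nontrivial stabiliser. Apply Step 2 and then Step 1 to each disc in turn. What remains of $L$ is a compact subset of the free part of $\varphi$. Cover it by finitely many compact sets with disjoint translates, and apply Step 1 with $H=1$ to each of them.
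\end{proof}

\subsection{Invariant handlebodies}

\begin{dfn}
An \emph{$\eta$-handlebody} for a smooth action is an invariant domain together with a finite invariant family of disjoint properly embedded discs that cut it into balls of diameter less than $\eta$. We require that no group element interchanges the two sides of a disc, and that these sides lie in different balls.
\end{dfn}

The essential feature of the following statement is that $K$ does not depend on the smooth action.

\begin{prp}\label{prp:handlebody}
For every $\eta>0$ there is a compact neighbourhood $K$ of $S$ such that every smooth action $\psi$ sufficiently close to $\varphi$ has an $\eta$-handlebody that contains $K$ in its interior and lies in the $\eta$-neighbourhood of $S$.
\end{prp}

\begin{proof}
Choose $\varepsilon<\eta/13$ so small that $3\varepsilon<\rho$ and that the $5\varepsilon$-neighbourhood of $S$ is not all of $M$.

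We first make some choices that depend only on $\varphi$. Triangulate $S$ finely and equivariantly. Let $S_1$ consist of small closed stars of the vertices and let $S_2$ consist of the closed middle parts of the edges. We can arrange that $S=S_1\cup S_2$, that both sets are $\varphi$-invariant, and that their components are trees of diameter less than $\varepsilon$. The set $Z=S_1\cap S_2$ is finite. Choose open neighbourhoods $O_i$ of $S_i$ inside the $\varepsilon$-neighbourhood of $S$ whose components have diameter less than $\varepsilon$.

Apply Lemma~\ref{lem:ball} to one point of each orbit in $Z$ and take orbits. We find an open neighbourhood $O_0$ of $Z$ such that every smooth $\psi$ close to $\varphi$ has an invariant union $B$ of disjoint balls with
\[
O_0\subset B\subset O_1\cap O_2 .
\]
Removing short arcs at the points of $Z$ from $S_i$, we obtain disjoint $\varphi$-invariant compact forests $T_i\subset S_i$ with $S\subset T_1\cup T_2\cup O_0$. Choose disjoint $\varphi$-invariant open neighbourhoods $U_i\subset O_i$ of $T_i$. Since trees are contractible, $T_i$ has an open neighbourhood $V_i$ all of whose loops are null-homotopic in a fixed compact subset $A_i$ of $U_i$. Finally, let $K$ be a $\varphi$-invariant compact neighbourhood of $S$ in $V_1\cup V_2\cup O_0$.

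Now let $\psi$ be a smooth action close to $\varphi$, and let invariance refer to $\psi$. We choose $B$ as above, invariant open sets $U_i'$ with $A_i\subset U_i'\subset U_i$, and an invariant domain $Y$ with
\[
K\subset Y\subset V_1\cup V_2\cup O_0
\]
whose boundary is transverse to $\partial B$. Put $\Omega_i=U_i'\cup\inte B\subset O_i$. Starting from $(Y,\emptyset)$, we apply Lemma~\ref{lem:compress} three times, always denoting the result by $(Y,\Gamma)$.

\emph{First round.} We compress in $B$. Afterwards $\partial Y\cap B$ consists of discs and spheres. So a component of $\partial Y$ is either a sphere in $B$, or the union of a single component of $\partial Y\setminus\inte B$ with discs in $B$. The part outside $\inte B$ has not been changed and lies in exactly one of the sets $V_i$. We say that the surface has \emph{type} $i$, and we count the spheres in $B$ as surfaces of type $1$. A surface of type $i$ lies in $\Omega_i$, and all its loops are null-homotopic in $\Omega_i$.

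\emph{Second round.} Let $F_2$ be the union of the surfaces of type $2$. Since $U_1$ and $U_2$ are disjoint, $F_2$ meets $\Omega_1$ in finitely many properly embedded open discs. By van Kampen's theorem, all loops in the surfaces of type $1$ are null-homotopic in $\Omega_1\setminus F_2$. Choose an invariant domain in $\Omega_1\setminus F_2$ whose interior contains these surfaces, together with null-homotopies of generators of their fundamental groups. We compress in this domain. This leaves $F_2$ unchanged and replaces the surfaces of type $1$ by spheres in $O_1$.

\emph{Third round.} Choose an invariant domain in $\Omega_2$, with boundary transverse to $\partial Y$, whose interior contains $F_2$ and null-homotopies of generators for all its components. We compress in this domain. This replaces $F_2$ by spheres in $O_2$. A sphere from the second round may be compressed as well. It is then replaced by spheres that lie in the union of the original sphere and the components of $O_2$ meeting it.

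At the end, $Y\cup\Gamma$ lies in $O_1\cup O_2$, and $\partial Y$ consists of spheres of diameter less than $3\varepsilon$. By Lemma~\ref{lem:fill}, $Y$ is contained in an invariant union of disjoint balls of diameter at most $6\varepsilon$. Enlarge these balls slightly and attach thin invariant tubes around the arcs of $\Gamma$ that lie outside them. The result is a neighbourhood $X_0$ of $Y\cup\Gamma$ inside the $5\varepsilon$-neighbourhood of $S$. We cut the tubes along the normal discs at a sufficiently dense finite invariant set of points. We take at least two points on each arc and avoid the points at which an arc is reversed. This makes $X_0$ a $7\varepsilon$-handlebody.

By absorption, an equivariant diffeomorphism $f$ maps $K$ into $\inte X_0$. It is a composition of three diffeomorphisms, each supported in $O_1$ or in $O_2$, and so $d(f,\id)<3\varepsilon$. Hence $f^{-1}(X_0)$ is the required handlebody.
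\end{proof}

\subsection{Proof of the stability theorem}

It suffices to show, for every small $\varepsilon>0$, that after an adjustment $\psi_n$ and $\psi_n'$ are conjugate for large $n$ by a homeomorphism within distance $3\varepsilon$ of the identity.

As above, cover $S$ by two $\varphi$-invariant open sets $O_1,O_2$ whose components have diameter less than $\varepsilon$. Choose compact sets $C_i\subset O_i$ whose interiors still cover $S$. Choose $\eta<\varepsilon$ such that every set of diameter less than $\eta$ in the $\eta$-neighbourhood of $S$ lies in $C_1$ or in $C_2$. Let $K$ be given by Proposition~\ref{prp:handlebody}. By Proposition~\ref{prp:away} we may assume that $\psi_n$ and $\psi_n'$ agree on $M\setminus\inte K$.

Fix a large $n$, write $\psi=\psi_n$ and $\psi'=\psi_n'$, and let $X$ be the $\eta$-handlebody for $\psi$ from Proposition~\ref{prp:handlebody}, with family of discs $\mathcal D$. The two actions agree on a neighbourhood of $M\setminus\inte X$. In particular, $X$ and the family of curves $\partial D$, $D\in\mathcal D$, are also invariant under $\psi'$.

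\emph{New discs.} Let $\mathcal D_1\subset\mathcal D$ be the smallest $\psi$-invariant subfamily that contains every disc adjacent to a ball not contained in $C_2$. Its discs lie in $\psi(G)C_1$ and hence, for large $n$, in a $\psi'$-invariant open set $O\subset O_1$. Each piece $Q$ into which $\mathcal D_1$ cuts $X$ is a single ball or a connected union of balls in $C_2$. In either case $\diam Q<\varepsilon$.

The curves $\partial D$, $D\in\mathcal D_1$, are null-homotopic in $X\cap O$. We apply Theorem~\ref{thm:MY}(ii) to $\psi'$, one orbit of curves at a time, each time cutting along the discs already found. By van Kampen's theorem the remaining curves stay null-homotopic. We obtain a $\psi'$-invariant family of disjoint discs $D'\subset X\cap O$ with $\partial D'=\partial D$. They have diameter less than $\varepsilon$.

The components of $X$ are handlebodies. So cutting $X$ along either family of discs yields handlebodies, and these correspond to the components of $\partial X$ cut along the curves. Let $Q'$ be the new piece corresponding to $Q$, and let $x\in Q$. The frontier of $Q'$ lies in the union of $Q\cap\partial X$ and discs $D'$ that meet $Q$, and thus in $B_{2\varepsilon}(x)$. Since $X$ lies within $\varepsilon$ of the nowhere dense set $S$, the piece $Q'$ cannot contain the connected set $M\setminus B_{2\varepsilon}(x)$ if $\varepsilon$ is small. Therefore
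\begin{equation}\label{eq:small}
Q'\subset B_{2\varepsilon}(x).
\end{equation}
In particular, the pieces $Q'$ are orientable. Continuing with Theorem~\ref{thm:MY}(ii) inside them, we find discs $D'$ with $\partial D'=\partial D$ for all remaining $D\in\mathcal D$. Together all the new discs form a disjoint $\psi'$-invariant family $\mathcal D'$.

\emph{The conjugation.} We define an equivariant homeomorphism $h\colon(M,\psi)\to(M,\psi')$. On $M\setminus\inte X$ it is the identity. The discs $D$ and $D'$ have the same stabiliser, namely that of their common boundary. By Lemma~\ref{lem:cone}, applied to one disc of each orbit, $h$ extends equivariantly with $h(D)=D'$.

Let $P$ be one of the balls into which $\mathcal D$ cuts $X$. The corresponding piece $P'$ of $X$ cut along $\mathcal D'$ is a handlebody bounded by the sphere $h(\partial P)$, so it is a ball. By Lemma~\ref{lem:cone} again, $h$ extends equivariantly with $h(P)=P'$.

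The resulting homeomorphism maps each $Q$ onto $Q'$. By \eqref{eq:small} it satisfies $d(h,\id)<3\varepsilon$. This proves Theorem~\ref{thm:stability}. \qed

\subsection{Existence and uniqueness of resolutions}\label{sub:resolution}

We now prove the main theorem.

(i) By Theorem~\ref{thm:stability} and the local contractibility of the homeomorphism group, there is a decreasing sequence $\delta_n\to0$ with the following property. Any two smooth actions within $\delta_n$ of $\varphi$ are conjugate by a homeomorphism that is isotopic to the identity through homeomorphisms within $2^{-n}\varepsilon$ of the identity.

By Pardon's theorem there are smooth actions $\psi_n$ within $\delta_n$ of $\varphi$. Write $\psi_{n+1}=h_n\psi_nh_n^{-1}$ with such homeomorphisms $h_n$, and put $\psi=\psi_1$. For $1-\frac1n\leq t\leq1-\frac1{n+1}$, let $p_t$ run from $h_{n-1}\cdots h_1$ to $h_n\cdots h_1$ by means of the $n$-th isotopy. As $t\to1$, the homeomorphisms $p_t$ converge uniformly to a map $p_1$, and the whole homotopy stays within $\varepsilon$ of the identity. Passing to the limit in
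\[
h_n\cdots h_1\circ\psi(g)=\psi_{n+1}(g)\circ h_n\cdots h_1
\]
gives $p_1\circ\psi(g)=\varphi(g)\circ p_1$.

(ii) Let $\pi\colon N\to M$ be a resolution, let $\theta$ be the action on $N$, and let $f\colon N\to M$ be a diffeomorphism close to $\pi$. For $x\in N$ and $g\in G$ we have
\[
d\bigl(f(\theta(g)x),\varphi(g)f(x)\bigr)\leq d(f,\pi)+d\bigl(\varphi(g)\pi(x),\varphi(g)f(x)\bigr).
\]
Hence the smooth action $f\theta f^{-1}$ tends to $\varphi$ as $f$ tends to $\pi$. Choose $f'$ for $\pi'$ in the same way. By Theorem~\ref{thm:stability} the two resulting actions on $M$ are conjugate by a homeomorphism $k$ close to the identity. Then $h=f'^{-1}kf$ is equivariant, and
\[
d(\pi'h,\pi)\leq d(\pi',f')+d(k,\id)+d(f,\pi)
\]
can be made arbitrarily small. \qed

\subsection{Proof of the corollaries}

In the proof of (i), the actions $p_t\psi p_t^{-1}$ on the $n$-th interval are conjugates of $\psi_n$ by homeomorphisms within $2^{-n}\varepsilon$ of the identity. So they form a continuous path of actions from $\psi$ to $\varphi$. If $\varepsilon$ and $\delta_1$ are small, this path lies in any prescribed neighbourhood of $\varphi$.

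\begin{proof}[Proof of Corollary~\ref{cor:sphere}]
The smooth action $\psi$ on $S^3$ is conjugate to an orthogonal one \cite{DL}, and uniqueness follows from (ii). For the extension to the ball, let $G$ act on the sphere of radius $t<1$ by $p_t\psi p_t^{-1}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:space}]
Let $\varphi'$ be a continuous action close to $\varphi$. Join $\varphi$ and $\varphi'$ by short paths to smooth actions $\psi$ and $\psi'$. By Theorem~\ref{thm:stability} these are conjugate by a homeomorphism that is joined to the identity by a small isotopy. Conjugating $\psi$ by this isotopy completes a short path from $\varphi$ to $\varphi'$. Thus the space is locally path connected, and each component contains a smooth action.

Cover a path between two smooth actions by a finite chain of open sets, in each of which all smooth actions are conjugate by homeomorphisms isotopic to the identity. Consecutive sets have a smooth action in common by Pardon's theorem. So the endpoints of the path are conjugate by such a homeomorphism. The converse is clear.
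\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:orbit}]
Let $x\in M$. Apply Lemma~\ref{lem:ball} to the actions $f\theta f^{-1}$ from the proof of (ii) and pull the balls back by $f$. This shows that $\pi^{-1}(x)$ has a neighbourhood basis of $G_x$-invariant smooth balls $B$. The action on each $B$ is conjugate to an orthogonal one. Hence $B^H$ is contractible for $H<G_x$, and $B/(H\cap G_x)$ is contractible for every $H<G$. So the fibres of $N^H\to M^H$ and of $N/H\to M/H$ are cell-like.

In the oriented case $N/G$ is a $3$-manifold, and $M/G$ is a finite-dimensional cell-like image of it. By theorems of Daverman and Edwards, a manifold of dimension at least three and such an image become homeomorphic after multiplication by $\R^2$ (cf.\ \cite{Daverman}).
\end{proof}

\subsection{Higher dimensions}\label{sub:higher}

Uniqueness already fails on $S^4$. Giffen constructed smooth cyclic actions on $S^4$ that fix a knotted $2$-sphere \cite{Giffen}. Collapse the complement of a small invariant open ball about a fixed point. This exhibits such an action as a resolution of an orthogonal action to which it is not conjugate. Shrinking the complement instead of collapsing it shows that Theorem~\ref{thm:stability} fails as well.

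Existence fails for a free involution of $S^4$ whose quotient is not smoothable \cite{Ruberman}. A resolution would induce a cell-like map from a smooth $4$-manifold onto the quotient, and such a map is a limit of homeomorphisms \cite{Quinn}. For the analogous obstruction in dimensions above four we refer to the introduction of \cite{Pardon}.

\end{document}
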